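\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\db{\bar\partial}
\def\dimL{\dim_\Lambda}
\def\ch{\operatorname{ch}}
\def\rk{\operatorname{rk}}
\def\im{\operatorname{im}}
\def\Im{\operatorname{Im}}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cF{\mathcal F}
\def\cG{\mathcal G}
\def\cH{\mathcal H}
\def\cN{\mathcal N}
\def\cO{\mathcal O}

\title{On the completeness of lattice systems of coherent states\\
with several degrees of freedom}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}\noindent
Coherent states attached to a lattice in $\C^N$ with cell volume $S$ are
studied. Under an explicit condition, satisfied by almost every lattice, the
system is shown to be complete exactly when $S\le\pi^N$ and to be a frame
exactly when $S<\pi^N$. For $N\le3$ the condition says only that the quotient
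torus has no proper subvarieties of positive dimension. For $N=2$ the
completeness problem and the frame problem are solved for all lattices.
\end{abstract}

\noindent{\bf 1.} The coherent states of one oscillator, taken at the points
of a lattice with cell area $S$, form a complete system if and only if
$S\le\pi$. This is the theorem of Perelomov [1] and of Bargmann, Butera,
Girardello and Klauder [2]. The system is a frame if and only if $S<\pi$ [3].

A footnote in [1] suggests that everything carries over to $N$ degrees of
freedom. The condition $S\le\pi^N$ is indeed necessary, but it is not
sufficient, as the product of a sparse plane lattice and a very dense one
shows. Less obvious dense lattices that give no frame were found by
Gr\"ochenig and Lyubarskii [4]. Luef and Wang [5, Problem A] asked whether the
cell volume decides the frame property for almost all lattices. They proved
that $S<\pi^NN!/N^N$ suffices for the lattices they call transcendental, and
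conjectured that this bound is sharp. Another argument [6] gives the condition
$S<\pi^N/N!$. These are the best general bounds, for frames or for
completeness, that I know of.

We show here that for almost every lattice the true threshold is $\pi^N$, in
every dimension, and that completeness persists at the threshold. This answers
the question of [5] and shows that the conjectured bound is not sharp. For two
degrees of freedom we also determine all the lattices to which the volume
criterion does not apply. The method is to build coherent sheaves on the torus
$\C^N/\Lambda$ from the entire functions that vanish on the lattice. Its
sources, and the cases left open, are discussed at the end.

\medskip\noindent{\bf 2.} We first fix the notation. For $b=(b_1,\dots,b_N)$
with $b_j\ge0$, let $F_b$ be the Hilbert space of entire functions with
reproducing kernel $\exp\sum b_jz_j\bar w_j$. If all $b_j>0$, these are the
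entire functions square integrable with the weight $\exp(-\sum b_j|z_j|^2)$.
If $b_j=0$, they do not depend on $z_j$. A number $t$ used as an index stands
for $(t,\dots,t)$. Multiplication is a contraction
$F_b\otimes F_{b'}\to F_{b+b'}$. The displacement operators
\be\label{U}
U^b_\lambda f(z)=\exp\Big(\sum b_j\big(z_j\bar\lambda_j-\tfrac12|\lambda_j|^2
\big)\Big)f(z-\lambda)
\ee
are unitary, and
$U^b_\lambda U^b_\mu=\exp(-i\Im\sum b_j\lambda_j\bar\mu_j)\,U^b_{\lambda+\mu}$.
Up to a complex conjugation, which changes nothing below, the coherent state
$|\alpha\rangle$ is the function $U^1_\alpha1\in F_1$.

Let $\Lambda\subset\C^N$ be a lattice with cell $\mathcal C$ of volume $S$,
and put
\[ X=\C^N/\Lambda,\qquad v(t)=t^NS/\pi^N. \]
We identify a Hermitian form $H$ with the class of
$\frac i{2\pi}\partial\db H(z,z)$ on $X$, and write $\omega$ for the form
$|z|^2$. Thus $\int_Xe^{t\omega}=v(t)$. By the Appell--Humbert theorem, $H$ is
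the class of a line bundle if and only if $\Im H(\Lambda,\Lambda)\subset\pi\Z$.
The pull-back of that bundle to $\C^N$ is trivial, with periodic metric
$|f|^2e^{-H(z,z)}$. Liouville's theorem then gives the following remark.

\smallskip\noindent(L) {\em If the pull-back of a line bundle of class $H$ has
a nonzero holomorphic section whose periodic norm is $O(e^{a|z|^2/2})$,
$a\in\mathbb R$, then $H+a\omega\ge0$.}
\smallskip

We shall also use theta functions of one variable. Given $\delta>0$, let
$\Gamma\subset\C$ be a square lattice with cell area $2\pi/\delta$. The entire
functions fixed by all $U^\delta_\gamma$, $\gamma\in\Gamma$, are the sections
of a line bundle of degree two. A basis $\theta_1,\theta_2$ has no common
zeros, so $|\theta|^2=|\theta_1|^2+|\theta_2|^2\asymp e^{\delta|z|^2}$. Put
$\theta^\xi_i=U^\delta_\xi\theta_i$. Up to a common unimodular factor this
pair depends only on $\xi\in\C/\Gamma$. The mean over a cell of $\Gamma$ is
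written $\int d\xi$.

\medskip\noindent{\bf 3.} Let $V_t$ be the space of functions in $F_t$ that
vanish on $\Lambda$. Let $R_t$ be the space of relations, that is, of sequences
$(b_\lambda)$ with
\[ \sum|b_\lambda|^2e^{t|\lambda|^2}<\infty,\qquad
\sum b_\lambda f(\lambda)=0\quad\mbox{for all }f\in F_t. \]
The system $\{|\lambda\rangle\}_{\lambda\in\Lambda}$ is complete if and only
if $V_1=0$.

By [7], it is a frame if and only if no nonzero entire function with
$|f|\le Ce^{|z|^2/2}$ vanishes on $\Lambda$. It is a Riesz sequence if and
only if it satisfies no nontrivial weak linear relation with bounded
coefficients. Both properties survive small perturbations of the lattice ([8],
and duality for the second). Replacing $F_1$ by $F_t$ amounts to replacing
$\Lambda$ by $\sqrt t\,\Lambda$. Hence
\be\label{FR}
\begin{array}{rcl}
\mbox{frame}&\Longleftrightarrow&V_t=0\mbox{ for some }t>1,\\
\mbox{Riesz sequence}&\Longleftrightarrow&R_t=0\mbox{ for some }t<1.
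\end{array}
\ee

We measure these spaces by their von Neumann dimension, in the spirit of [9].
Consider a weighted $L^2$ space of vector-valued functions on $\C^N$ or on
$\Lambda$, or a finite sum of such spaces. Suppose it carries unitary
operators $U_\lambda$ with $U_\lambda1_AU_\lambda^*=1_{A+\lambda}$. Operators
given on a closed subspace are extended by zero. For an operator $T\ge0$, and
for a closed invariant subspace $M$ with projection $\Pi_M$, put
\[ \tau(T)=\operatorname{Tr}(1_{\mathcal C}T1_{\mathcal C}),\qquad
\dimL M=\tau(\Pi_M). \]

\noindent{\bf Lemma 1.} {\em Let $\Lambda$ act on a probability space by
measure-preserving maps. Let $T_\xi$ be a measurable family of bounded
operators between two spaces of the above kind. Suppose that
$U_\lambda T_\xi U_\lambda^*=T_{\lambda\xi}$, up to a unimodular constant on
each summand of the target. Then
$\int\tau(T_\xi^*T_\xi)\,d\xi=\int\tau(T_\xi T_\xi^*)\,d\xi$. The projections
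onto $(\ker T_\xi)^\perp$ and onto $\overline{\im T_\xi}$ have the same mean
trace.}

\smallskip Indeed, the mean square $m(\lambda,\mu)$ of the Hilbert--Schmidt
norm of $1_{\mathcal C+\lambda}T_\xi1_{\mathcal C+\mu}$ depends only on
$\lambda-\mu$. So $\sum_\lambda m(\lambda,0)=\sum_\mu m(0,\mu)$, which is the
first claim. The second follows by applying the first to the partial isometry
in the polar decomposition of $T_\xi$. \hfill$\square$

\smallskip The space $F_t$ has dimension $v(t)$. The space of sequences on
$\Lambda$ with weight $e^{-t|\lambda|^2}$ has dimension one. If $Q_t$ is the
closure of the image of $F_t$ in it, then
\be\label{dim}
\dimL V_t+\dimL Q_t=v(t),\qquad\dimL Q_t\le1,
\ee
with equality in the last formula exactly when $R_t=0$. Thus $V_t\ne0$ if
$v(t)>1$, and $R_t\ne0$ if $v(t)<1$.

Take $\delta=t-s>0$. Multiplication by $\prod_j\theta_1^{\xi_j}(z_j)$ maps
$Q_s$ into $Q_t$, injectively for almost all $\xi$. Lemma 1 gives
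$\dimL Q_s\le\dimL Q_t$, and so
\be\label{lip}
\dimL V_t-\dimL V_s\le v(t)-v(s),\qquad s<t.
\ee
This has two consequences, valid for every lattice.

\smallskip\noindent(a) {\em If $V_s=0$ for all $s<1$, then $V_1=0$.}

\noindent(b) {\em A complete system $\{|\lambda\rangle\}$ stays complete when
all states with $\lambda$ in a complex affine hyperplane are removed.}
\smallskip

The first is immediate. For the second, let $0\ne f\in F_1$ vanish at all
lattice points outside the hyperplane $\ell=0$. Then
$g=\ell f\in V_{1+\varepsilon}$, and
$\varepsilon\|g\|^2_{1+\varepsilon}\to0$ as $\varepsilon\to0$ by dominated
convergence. Since
$\dimL V_{1+\varepsilon}\ge\|1_{\mathcal C}g\|^2_{1+\varepsilon}/
\|g\|^2_{1+\varepsilon}$, we get $\dimL V_{1+\varepsilon}/\varepsilon\to\infty$.
This contradicts (\ref{lip}), because $V_1=0$.

\medskip\noindent{\bf 4.} We can now state the results. As in [5], the lattice
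is called {\em transcendental} if $X$ has no analytic subset of dimension
$1,\dots,N-1$. We call a class $\Delta$ of type $(2,2)$ {\em positive} if
$\int_X\Delta\,\eta^{N-2}>0$ for every K\"ahler class $\eta$.

\smallskip\noindent{\bf Assertion 1.} {\em Let $\Lambda$ be transcendental. If
$N\ge4$, assume also that $X$ carries no positive rational class of type
$(2,2)$.

If $S>\pi^N$, the system $\{|\lambda\rangle\}$ is an incomplete Riesz
sequence.

If $S<\pi^N$, it is a frame, and it stays complete after the removal of any
finite number of states.

If $S=\pi^N$, it is complete, but is neither a frame nor a Riesz sequence. It
stays complete after the removal of any $N$ states.}

\smallskip The hypotheses hold for $\Lambda=A(\Z^N+\Phi\Z^N)$ whenever
$A\in GL_N(\C)$ and the entries of $\Phi$ are algebraically independent over
$\mathbb Q$. So they hold for almost every lattice of any given volume. To see
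this, take a rational class of degree $2p$, $0<p<N$. The condition that it be
of type $(p,p)$ is a system of polynomial equations in $\Phi$ with rational
coefficients. If these hold for our $\Phi$, they hold identically. The class
is then annihilated by all complex structures on $\mathbb R^{2N}$, acting as
derivations. These span the Lie algebra $\mathfrak{sl}_{2N}(\mathbb R)$, so
the class is zero. In particular $X$ has no subvariety of codimension $p$.

For $N=2$ no hypothesis is needed. Call a nonzero Hermitian form $H\ge0$ on
$\C^2$ {\em exceptional} for $\Lambda$ if, for some integer $r\ge1$,
\be\label{exc}
r\,\Im H(\Lambda,\Lambda)\subset\pi\Z,\qquad
S\det H=\pi^2\Big(1-\frac1r\Big).
\ee

\noindent{\bf Assertion 2.} {\em Let $\Lambda$ be any lattice in $\C^2$.

The system $\{|\lambda\rangle\}$ is complete if and only if $S\le\pi^2$ and no
exceptional form satisfies $H(z,z)<|z|^2$ for all $z\ne0$.

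It is a frame if and only if $S<\pi^2$ and no exceptional form satisfies
$H(z,z)\le|z|^2$ for all $z$.}

\smallskip The case $r=1$ is the one-dimensional obstruction: a linear
function maps $\Lambda$ onto a plane lattice that is too sparse. The cases
$r\ge2$ have no one-dimensional analogue. For example, suppose that a positive
multiple of $\omega$ is a polarization of type $(1,2)$. Half of this
polarization is exceptional with $r=2$, so the system is incomplete as soon as
$S>\pi^2/2$.

For $N=1$, Assertion 1 is contained in [1], [3]. From now on $N\ge2$.

\medskip\noindent{\bf 5.} Suppose that $V_s\ne0$, and fix $\varepsilon>0$. Put
$s_0=0$ and $s_k=s+(k-1)\varepsilon$ for $k\ge1$. We define Hilbert spaces
$E_k$, whose elements for $k\ge1$ are entire functions with values in
$E_{k-1}$:
\be\label{E}
E_0=\C,\qquad E_1=V_s,\qquad
E_{k+1}=\{y\in F_\varepsilon\otimes E_k:\ d_k(z)y(z)\equiv0\}.
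\ee
Here $d_k(x):E_k\to E_{k-1}$ is evaluation at $x$, and $d_0=0$. Clearly
\[ d_k(x)d_{k+1}(x)=0,\qquad\|d_k(x)\|\le e^{(s_k-s_{k-1})|x|^2/2}. \]
Our purpose is to show that this complex has finite-dimensional homology at
every point $x$.

For a vector $a$ with all components at least $s_k$, put
$P_k(a)=F_{a-s_k}\otimes E_k$. The formula $(dy)(z)=d_k(z)y(z)$ defines a
contraction $d:P_k(a)\to P_{k-1}(a)$. Let $Z_k(a)$ be its kernel. Tensor
products of the operators (\ref{U}) act on all $E_k$ and $P_k(a)$ and commute
with $d$. By construction, $P_{k+1}(s_{k+1})=E_{k+1}=Z_k(s_{k+1})$ for $k\ge1$.

\smallskip\noindent{\bf Lemma 2.} {\em Let $a\ge s_{k+1}$. For some $\eta>0$,
the spectral subspace $M_k(a)\subset Z_k(a)$ of $dd^*$ corresponding to
$[0,\eta]$ has finite $\Lambda$-dimension.}

\smallskip On $Z_k(a)\ominus M_k(a)$ the operator $d$ has a bounded right
inverse commuting with the $U_\lambda$. We denote it by $L$.

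The proof is by induction on $k$. For $k=0$ the whole space $F_a$ has finite
dimension. For $k\ge1$ and $a=s_{k+1}$ we may take $M_k(a)=0$. So it is enough
to pass from $a'\ge s_{k+1}$ to the vector $a$ obtained by adding some
$\delta<\varepsilon$ to the $j$th component of $a'$. Let $a''$ be obtained by
subtracting $\delta$ instead. Then $a''>s_k$, and the lemma is known for
$Z_k(a')$ and for $Z_{k-1}(a'')$.

In one variable, for $b>\delta$, the sequence
\[ 0\to F_{b-\delta}\xrightarrow{\ \Theta'\ }F_b\oplus F_b
\xrightarrow{\ \Theta\ }F_{b+\delta}\to0, \]
\[ \Theta'g=(-\theta_2g,\theta_1g),\qquad
\Theta(f_1,f_2)=\theta_1f_1+\theta_2f_2, \]
is exact. Only the surjectivity needs comment. The smooth preimage
$f(\bar\theta_1,\bar\theta_2)/|\theta|^2$ of $f$ has $\db$-derivative
$\Theta'g$, where
\[ g=f\,\overline{(\theta_1\theta_2'-\theta_2\theta_1')}\,/|\theta|^4,\qquad
|g|\le C|f|e^{-\delta|z|^2}. \]
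It is corrected by solving $\db u=g$ with H\"ormander's estimate for the
weight $e^{-(b-\delta)|z|^2}$.

We use this sequence in the variable $z_j$, with $\theta^\xi$ in place of
$\theta$. We obtain exact sequences
$0\to P_i(a'')\to P_i(a')^2\to P_i(a)\to0$ for $i\le k$. They commute with
$d$, and their bounds do not depend on $\xi$. Let $\Theta^+$ be the right
inverse of $\Theta$ of minimal norm.

Take $y\in Z_k(a)$. Then $d\Theta^+y=\Theta'y''$ for a unique
$y''\in Z_{k-1}(a'')$. Let $\Pi''$ and $\Pi'$ be the projections onto
$M_{k-1}(a'')$ and $M_k(a')^2$. Put
\[ y'=\Theta^+y-\Theta'L(1-\Pi'')y'',\qquad T_\xi y=(\Pi''y'',\,\Pi'y'). \]
Then $\Theta y'=y$ and $dy'=\Theta'\Pi''y''$. So if $T_\xi y=0$, then $y'$ is
a cycle, $y'=dLy'$, and $y=\Theta\,dLy'$.

The family $T_\xi$ satisfies the hypothesis of Lemma 1 for the action
$\xi\mapsto\xi+\lambda_j$ on $\C/\Gamma$. Let $K_\xi$ be the projection onto
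$Z_k(a)\ominus\ker T_\xi$, and let $K=\int K_\xi\,d\xi$. Then $K$ commutes
with the $U_\lambda$, and
\[ \tau(K)\le\dimL M_{k-1}(a'')+2\dimL M_k(a')<\infty. \]
For every $y\in Z_k(a)$ we have
$(1-K_\xi)y=\sum_i\theta^\xi_i(z_j)\,dw_{i,\xi}$, where
$w_{i,\xi}\in P_{k+1}(a')$ and $\|w_{i,\xi}\|\le C\|y\|$.

We average this identity. Put $W_i(u)=\int\theta_i^\xi(u)\,w_{i,\xi}\,d\xi$ for
$u\in\C$. For $\gamma\in\Gamma$,
\[ U^\delta_\gamma W_i(u)=\int e^{-2i\delta\Im\gamma\bar\xi}\,
\theta_i^\xi(u)\,w_{i,\xi}\,d\xi. \]
The exponentials are distinct characters of $\C/\Gamma$. Apply Bessel's
inequality and integrate over $u$ in a cell of $\Gamma$. This shows that $W_i$
has norm at most $C\|y\|$ in $F_\delta(\C)\otimes P_{k+1}(a')$. Setting
$u=z_j$, we obtain
\[ (1-K)y=dw,\qquad w\in P_{k+1}(a),\qquad\|w\|\le C_1\|y\|. \]

Choose $\eta$ with $C_1\sqrt\eta=1/2$. For $y\in M_k(a)$ we get
$\langle(1-K)y,y\rangle=\langle w,d^*y\rangle\le\|y\|^2/2$. So the projection
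$\Pi$ onto $M_k(a)$ satisfies $\Pi\le2\Pi K\Pi$. By Lemma 1,
$\tau(\Pi)\le2\tau(K^{1/2}\Pi K^{1/2})\le2\tau(K)<\infty$. \hfill$\square$

\smallskip\noindent{\bf Lemma 3.} {\em For all $x$ and $k$, the image of
$d_{k+1}(x)$ has finite codimension in $\ker d_k(x)$.}

\smallskip Let $k\ge1$ and $Y=\ker d_k(x)$. We work with bounded operators
defined on $Y$, and all weights are now numbers. We first prove the following.

\smallskip\noindent$(*)$ {\em Let $y:Y\to P_i(b)$ be such that $dy$ is
compact. Let $a>b$ and $a\ge s_{i+1}$. Then there is $w:Y\to P_{i+1}(a)$ such
that $y-dw$ is compact as an operator into $P_i(a)$.}
\smallskip

Apply Lemma 2 for $i$ and $i-1$, together with the polar decomposition of $d$.
We find that $P_i(a)$ is the orthogonal sum of three spaces:
$Z_i(a)\ominus M_i(a)$, a spectral subspace of $d^*d$ on which $d$ is bounded
below, and an invariant subspace $M$ with $\dimL M<\infty$. The first
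component of $y$ has the form $dw$. The second is compact because $dy$ is. For
the third, note that $\Pi_M1_A$ is Hilbert--Schmidt for bounded $A$. Moreover,
since $b<a$, the norm of $(1-1_A)y$ tends to zero as the ball $A$ grows. This
proves $(*)$.

Let $\iota$ denote contraction with the vector $z-x$ on
$P_i(b)\otimes\bigwedge^j\C^N$. It commutes with $d$. This Koszul complex is
exact, except that for $j=0$ the image of $\iota$ consists of the functions
vanishing at $x$. The usual homotopy takes the gradient and integrates it
along segments issuing from $x$. Both $\iota$ and the homotopy are bounded if
$b$ is allowed to increase by an arbitrarily small amount. We use finitely
many such increases, keeping $s_k\le b<s_{k+1}$.

Let $y_0:Y\to P_k(b)$ send a vector to the corresponding constant function.
Then $dy_0$ vanishes at $x$. So we find successively operators
$y_j:Y\to P_{k-j}(b)\otimes\bigwedge^j\C^N$, $1\le j\le k$, with
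$\iota y_j=dy_{j-1}$. Note that $dy_k=0$.

We now go back. Put $w_{k+1}=0$. For $j=k,\dots,0$ we construct $w_j$ so that
$y_j-\iota w_{j+1}-dw_j$ is compact. This is possible by $(*)$, because
\[ d(y_j-\iota w_{j+1})=\iota\,(y_{j+1}-\iota w_{j+2}-dw_{j+1}) \]
is compact for $j<k$ by the previous step. For $j\ge1$ we apply $(*)$ with
some $a<s_{k+1}$. For $j=0$ we take $a=s_{k+1}$, so that $w_0$ has values in
$E_{k+1}$. Evaluation at $x$ shows that $1-d_{k+1}(x)w_0$ is a compact
operator on $Y$. The lemma follows. \hfill$\square$

\smallskip Let $\cD_k$ be the sheaf of holomorphic $E_k$-valued functions of
$x$. Let $\cH_k$ be the homology sheaves of the complex $(\cD_k,d_k(x))$.
These sheaves are coherent. Indeed, at a point $x_0$ split $E_k$ into three
parts: the image of $d_{k+1}(x_0)$, a finite-dimensional complement to it in
$\ker d_k(x_0)$, and a complement to this kernel. The block of $d_{k+1}(x)$
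from the third part to the first is invertible near $x_0$. Gaussian
elimination then splits any finite segment of the complex into a trivial
complex and a holomorphic complex of finite rank.

The lattice acts on $\cD_k$ by
\[ (\lambda y)(x)=e^{-s_k(x\cdot\bar\lambda-|\lambda|^2/2)}\,
U_\lambda\big[y(x-\lambda)\big]. \]
The multipliers cancel, so this is a genuine action. It commutes with $d$ and
preserves the pointwise norm $\|y(x)\|e^{s_k|x|^2/2}$. Thus $\cD_k$ and
$\cH_k$ descend to $X$, and {\em the $\cH_k$ are coherent sheaves on $X$.}

\medskip\noindent{\bf 6.} We next show how a relation acts on this complex. We
need two facts.

\smallskip\noindent{\bf Lemma 4.} {\em Let $\kappa>0$ and $p=1$ or $2$. Let
$g$ be a $\db$-closed current of bidegree $(N,q)$, $q\ge1$, with values in a
Hilbert space. Suppose that $|g|e^{\kappa|x|^2/2}\in L^p$, a finite measure
being allowed if $p=1$. If $q=N$, suppose also that $g$ annihilates the entire
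functions that are $O(e^{\kappa|x|^2/2})$. Then $g=\db u$, where
$|u|e^{\kappa|x|^2/2}\in L^p$ and $u$ is smooth wherever $g$ is.}

\smallskip This is the transpose of the weighted Koppelman formula of
Berndtsson and Andersson [10] with the weight
$e^{\kappa(x-\zeta)\cdot\bar\zeta}$. For test forms of type $(0,*)$ that
formula reads $f=\db Kf+K\db f+Pf$. Here $P$ is the projection onto $F_\kappa$
and occurs only in degree zero. The kernel of $K$ is the weight times a
convolution kernel that is smooth off the diagonal. It is bounded by
\[ C\big(|x-\zeta|^{1-2N}+|x-\zeta|^{-1}\big)\,
e^{\kappa(|x|^2-|\zeta|^2-|x-\zeta|^2)/2}. \]
One takes $u=\pm K^{\rm t}g$, and the estimate follows from Young's
inequality. \hfill$\square$

\smallskip Let $\cF$ be a coherent sheaf on $X$, and let $\phi$ be a
homomorphism from its pull-back to $\cO_{\C^N}$. We say that $\phi$ {\em decays
at rate $t$} if, for every local section $y$ of $\cF$, the function
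$|\phi(y)|e^{t|x|^2/2}$ is bounded on the preimage of each compact subset of
the domain of $y$.

\smallskip\noindent{\bf Lemma 5.} {\em If some $\phi\ne0$ decays at a rate
$t>0$, then $\cF$ has a torsion-free quotient $\cF'$ of rank $m\ge1$ with
$c_1(\cF')\le-mt\omega$. In particular, $X$ is projective.}

\smallskip The translates $U^t_\lambda\phi$ also decay at rate $t$. Choose a
maximal generically independent family of them, with $m$ members. Their common
kernel is the common kernel of all the translates. It is therefore invariant,
and defines a quotient $\cF'$ of rank $m$. Their exterior product is a nonzero
section of the pull-back of $(\det\cF')^*$. Its periodic norm is
$O(e^{-mt|x|^2/2})$ away from the singular set of $\cF'$, and hence everywhere
by the maximum principle. It remains to apply (L). \hfill$\square$

\smallskip Suppose now that
\be\label{bad}
V_s\ne0,\qquad R_{t'}\ne0,\qquad s<t<t'.
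\ee
Choose $\varepsilon$ so that $s_N<t$. After a translation we have a relation
$(b_\lambda)\in R_{t'}$ with $b_0=1$. It satisfies
$\sum|b_\lambda|e^{t|\lambda|^2/2}<\infty$.

By Lemma 4 we find successively $E_k^*$-valued forms $u_k$ of bidegree
$(N,N-1-k)$, for $0\le k\le N-1$, smooth outside $\Lambda$, such that
\be\label{u}
\db u_0=\sum b_\lambda\delta_\lambda,\qquad\db u_k=u_{k-1}d_k,\qquad
|u_k|\,e^{(t-s_k)|x|^2/2}\in L^1.
\ee
The right-hand sides are closed because $d_1(\lambda)=0$ and $d_{k-1}d_k=0$.
For the same reason $u_{N-1}d_N$ is holomorphic. It is also integrable, so it
vanishes.

If $y$ is a local section of $\cD_{N-1}$ with $dy=0$, then $u_{N-1}y$ is a
holomorphic $N$-form. It vanishes when $y$ is a boundary. Dividing by
$dx_1\wedge\dots\wedge dx_N$, we get a homomorphism $\phi$ on the pull-back of
$\cH_{N-1}$. An invariant section $y$ has norm $O(e^{-s_{N-1}|x|^2/2})$. So
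(\ref{u}) and the mean value inequality show that {\em $\phi$ decays at rate
$t$.} Finally, for a small sphere $\Sigma$ about the origin,
\be\label{res}
\int_\Sigma u_0=1.
\ee

To prove Assertion 1 we show that, under its hypotheses, (\ref{bad}) is
impossible. The torus is not projective, since it contains no curves. So
$\phi=0$ by Lemma 5. All proper analytic subsets of $X$ are finite, and
$d_1\ne0$. Hence on a small punctured ball $W$ about the origin we have
$\cH_0=0$, and $\cH_1,\dots,\cH_{N-1}$ are locally free. By induction on $k$,
the kernels and images of $d_k$, $k\le N-1$, are holomorphic subbundles
over $W$.

We claim that, for $W$ small enough,
\be\label{loc}
H^k(W,\cH_k)=0,\qquad1\le k\le N-2.
\ee
Here we may assume $N\ge3$. Note that for $N=3$, too, there is no positive
rational class of type $(2,2)$. By Poincar\'e duality such a class would be a
nonzero semipositive rational $(1,1)$-class on the dual torus. That torus
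would then have a nontrivial projective quotient. So $X$ would have a
nontrivial projective subtorus, and would contain a curve.

Filter $\cH_k$ so that each quotient either has finite support, or is
torsion-free with no subsheaf of intermediate rank. The double dual $\cF$ of a
quotient of the second kind is stable for every K\"ahler class $\eta$. The
theorem of Bando and Siu [11, Corollary 3] states that a stable reflexive
sheaf of rank $m$ satisfies
\[ \int_X\big(2m\,c_2(\cF)-(m-1)c_1(\cF)^2\big)\,\eta^{N-2}\ge0, \]
and that equality forces it to be locally free. The class in brackets is
rational and of type $(2,2)$, so it is not positive. Thus equality holds for
some $\eta$, and $\cF$ is locally free, in particular at the origin. Therefore
$\cH_k|_W$ is an iterated extension of trivial bundles. Since $H^k(W,\cO)=0$
for $1\le k\le N-2$, this proves (\ref{loc}).

We now construct on $W$ smooth $E_k$-valued $(0,k-1)$-forms $y_k$,
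$1\le k\le N-1$, with
\[ d_1y_1=1,\qquad d_{k+1}y_{k+1}=\db y_k. \]
The first exists because $d_1$ is onto. Given $y_k$, the form $\db y_k$ has
values in $\ker d_k$. If $k\le N-2$, its image in $\cH_k$ is $\db$-exact by
(\ref{loc}). So we can subtract from $y_k$ a form with values in $\ker d_k$
and arrange that $\db y_k$ has values in $\im d_{k+1}$. Then $y_{k+1}$ exists.

By (\ref{u}), (\ref{res}) and Stokes' theorem on $\Sigma\subset W$,
\[ 1=\int_\Sigma u_0d_1y_1=\pm\int_\Sigma u_1\wedge\db y_1=\dots=
\pm\int_\Sigma u_{N-1}\wedge\db y_{N-1}. \]
But $\db y_{N-1}$ has values in $\ker d_{N-1}$, on which $u_{N-1}$ vanishes
because $\phi=0$. This is a contradiction.

So $V_s\ne0$ implies $R_t=0$ for all $t>s$. Together with (\ref{dim}) this
gives
\[ V_t=0\quad\mbox{if }v(t)<1,\qquad R_t=0\quad\mbox{if }v(t)>1. \]
The statements on frames and Riesz sequences now follow from (\ref{FR}) and
(\ref{dim}), and so does incompleteness for $S>\pi^N$. For $S=\pi^N$,
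completeness follows from (a). The removal of $N$ states is covered by (b),
since $N$ points lie in a hyperplane. Finally, let $S<\pi^N$, and let
$f\in F_1$ vanish at all but finitely many lattice points. Its product with a
suitable nonzero polynomial lies in $V_t$ for all $t>1$, so $f=0$. This proves
Assertion 1.

\medskip\noindent{\bf 7.} We turn to Assertion 2. For the class $c=rH$,
conditions (\ref{exc}) say that $c$ is integral and $c^2=2r(r-1)$.

We first show that an exceptional form $H$ gives a nonzero entire function $f$
with
\be\label{f}
f|_\Lambda=0,\qquad|f(z)|^2\le Ce^{H(z,z)}.
\ee
If $r=1$, then $c$ is the pull-back of a positive class on an elliptic
quotient of $X$. We take a theta function on that curve vanishing at the
origin.

If $r\ge2$, then $c$ is a polarization of some type $(m_1,m_2)$, with
$m_1m_2=r(r-1)$. Since $r$ and $r-1$ are coprime,
$\gcd(r,m_1)\gcd(r,m_2)=r$. Hence $\Lambda$ has a unitary projective
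representation with multiplier $e^{i\Im H}$ and of dimension
$\prod_ir/\gcd(r,m_i)=r$: take the tensor product of two finite Heisenberg
representations. Combined with the displacement operators for the form $H$, it
defines a projectively flat Hermitian bundle on $X$ with Chern character
$re^H$. This bundle is positive, so it has exactly $r-1$ independent sections,
by Nakano vanishing and Riemann--Roch. Its second Chern number is
$(r-1)^2\ne0$. So these sections do not span a trivial subbundle, and some
nonzero section vanishes at a point. We displace that point to the origin and
take a nonzero component. This gives (\ref{f}).

Thus $V_t\ne0$ whenever $H<t\omega$. With (\ref{FR}) and (\ref{dim}), this
proves that the conditions of Assertion 2 are necessary. Their sufficiency
will follow from one statement:
\be\label{claim}
\mbox{\em if $V_s\ne0$, $s<t$ and $v(t)<1$, there is an exceptional form
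$H\le t\omega$.}
\ee
Indeed, let $S\le\pi^2$ and $V_1\ne0$. By (a) we can apply (\ref{claim}) with
$s<t<1$. Next let $S<\pi^2$, and suppose the system is not a frame. Then
(\ref{claim}) applies for every $t>1$ close to $1$. The inequality
$1-1/r\le v(t)$ bounds $r$, so only finitely many forms $H$ occur. One of them
must satisfy $H\le\omega$.

We prove (\ref{claim}). If $X$ is projective, write $t\omega=-B+\omega'$,
where $B$ lies in the real span of the integral $(1,1)$-classes and $\omega'$
is orthogonal to that span. We may assume $B$ rational, after replacing
$t\omega$ by a slightly smaller form and changing coordinates linearly. Since
$v(t)<1$, condition (\ref{bad}) holds for some $t'>t$. So we have the forms
$u_0,u_1$ and the homomorphism $\phi$ of Section 6.

The sheaf $\cE=\cD_1/d\cD_2$ is coherent, being an extension of a nonzero
ideal by $\cH_1$. We define a subsheaf $\cN\subset\cH_1$ as follows. If $X$ is
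not projective, $\cN=\cH_1$. If $X$ is projective, fix an ample class $A$ and
put
\[ \deg\cF=A\cdot\big(c_1(\cF)+t\omega\rk\cF\big),\qquad
\chi_t(\cF)=\int_X\ch(\cF)\,e^{t\omega}. \]
Then $\cN$ is the part of the Harder--Narasimhan filtration of $\cH_1$ made up
of the torsion and the factors of positive degree. In both cases Lemma 5 shows
that no nonzero homomorphism on $\cN$ decays at rate $t$.

The sheaf $\cE/\cN$ is torsion-free, and its double dual $\cG$ is a vector
bundle. The natural map $\rho:\cD_1\to\cG$ is onto outside a finite set, and
$d_1$ induces a nonzero map $\cG\to\cO$. We record two properties.

\smallskip\noindent(i) {\em The map $\cG\to\cO$ vanishes at the origin.}
Otherwise $\cG$ has a local section $y$ that maps to $1$. Since $\phi$
vanishes on $\cN$, the form $u_1$ factors through $\rho$ on a punctured
neighbourhood of the origin. There $u_0=\db(u_1y)$, contrary to (\ref{res}).

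\smallskip\noindent(ii) {\em Every torsion-free quotient $\cF$ of $\cG$, of
rank $m\ge1$, has $c_1(\cF)\ge-ms\omega$.} Indeed, the images of $m$ suitable
constant sections of $\cD_1$ have a nonzero exterior product. This is a
section of the pull-back of $\det\cF$ with periodic norm $O(e^{ms|x|^2/2})$,
and (L) applies.
\smallskip

If $X$ is not projective, then $\cG=\cO(-D)$, where $D$ is an effective
divisor, nonzero by (i). Its class $H$ is semipositive and not positive
definite. So it is exceptional with $r=1$, and $H\le s\omega$ by (ii).

Now let $X$ be projective. We show that
\be\label{chi}
\chi_t(\cG)\ge0.
\ee
Give the pull-back of $\cG^*$ a periodic metric multiplied by $e^{t|x|^2}$.
The $L^2$ index theorem for projective actions [12] says that the alternating
sum of the $\Lambda$-dimensions of the spaces of $L^2$ harmonic $(2,q)$-forms
is $\int\ch(\cG^*)e^{-t\omega}=\chi_t(\cG)$. So it suffices to show that a
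harmonic $(2,1)$-form $\gamma$ is zero.

Lemma 4, with $p=2$ and $\kappa=t-s$, gives a smooth $u$ with
$\db u=\gamma\rho$. The form $ud_2$ is holomorphic and square integrable, so
it vanishes. As in Section 6, $u$ defines a homomorphism on $\cN$ that decays
at rate $t$, and this is zero. Therefore $u=u'\rho$ and $\db u'=\gamma$ outside
a periodic discrete set. The form $u'$ is square integrable outside small
balls about the points of this set. In each ball we subtract a local solution
of the equation and apply Hartogs' theorem. This extends $u'$, and bounds its
norm in the ball by the norms of $u'$ in a surrounding shell and of $\gamma$.
The bounds are uniform by periodicity. So $\gamma$ has an $L^2$ primitive.
Being harmonic, it vanishes, and (\ref{chi}) is proved.

To finish we use Bridgeland stability [13], as in [14]. Let $\mathcal A$ be the
tilted abelian category generated by torsion sheaves, semistable sheaves of
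positive degree, and shifts $\cF[1]$ of semistable sheaves of nonpositive
degree. We have $\omega'^2\le0$ by the Hodge index theorem. So the slopes
\[ \nu_\beta=(\chi_t-\beta\rk)/\deg,\qquad\beta>0, \]
are those of the standard stability conditions attached to $B$ and multiples
of $A$. We use the following facts from [13].

Harder--Narasimhan and Jordan--H\"older filtrations exist, and the walls in
$\beta$ are locally finite. The ideal sheaf $I$ of the origin is semistable
for large $\beta$. For the Mukai form $(r,c,\chi)^2=c^2-2r\chi$, the Chern
character of a stable object has nonnegative square. The form has two positive
directions and is negative definite on the kernel of the central charge.
Consequently two stable objects of equal slope have nonnegative product, and
the product is zero only if their characters are proportional and isotropic.

By (ii), $\cG\in\mathcal A$. By (i), $\cG$ maps to $I$. The cokernel is
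torsion, and all Harder--Narasimhan factors of the kernel have nonpositive
degree. So $\cG$ is a subobject of $I$ in $\mathcal A$. Since
$\chi_t(I)=v(t)-1<0\le\chi_t(\cG)$, the object $I$ is unstable for small
$\beta$.

Let $\beta_0$ be the first wall, coming from large $\beta$, beyond which $I$
is unstable. At $\beta_0$ it has at least two stable factors, and their
characters add up to $\ch I=(1,0,-1)$, of square $2$. By the facts above there
are exactly two factors, both isotropic, with product $1$:
\[ 0\to\cG_1\to I\to\cG_2\to0. \]
The same facts show that an isotropic semistable object has only proportional
factors. So $\cG_1$ and $\cG_2$ are semistable for all $\beta$. The difference
of their slopes is affine in $\beta$, and $I$ is semistable above $\beta_0$.
Hence for $\beta<\beta_0$ this sequence is the Harder--Narasimhan filtration
of $I$, and $\nu_\beta(\cG_1)\ge\nu_\beta(\cG)$. Letting $\beta\to0$, we get
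$\chi_t(\cG_1)\ge0$.

Being a subobject of $I$, the object $\cG_1$ is a sheaf of some rank $r\ge1$.
Its product with $\ch I$ is $1$ and its square is zero. Therefore
\[ \ch\cG_1=(r,-c,r-1),\qquad c^2=2r(r-1). \]
The inequality $\deg\cG_2>0$ reads $A\cdot c>(r-1)\,t\,A\cdot\omega\ge0$. So
$c$ is nonzero and semipositive. Moreover
\[ (rt\omega-c)^2=2r\chi_t(\cG_1)\ge0,\qquad
A\cdot(rt\omega-c)=\deg\cG_1>0, \]
so that $c\le rt\omega$. Thus $H=c/r$ is the form required in (\ref{claim}).
This proves Assertion 2.

\medskip\noindent{\bf 8.} We close by relating the argument to earlier work in
algebraic geometry. When $t\omega$ is a rational class, the problem can be
posed on an abelian variety. There $\dimL V_t$ corresponds to a cohomological
rank function of the ideal of a point, in the sense of Jiang and Pareschi
[15]. Lahoz and Rojas [14] computed these functions on abelian surfaces of
Picard number one by means of Bridgeland stability. Ito [16] settled the
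remaining ambiguity there and treated further polarizations. The wall
computation at the end of Section 7 is theirs, and the bundles of rank $r$ are
the semihomogeneous bundles that appear in those papers.

The spaces (\ref{E}) imitate Priddy's Koszul complex and the iterated kernel
bundles used for syzygies of abelian varieties [17]. The use of the
Bando--Siu theorem to control sheaves on general tori is due to Voisin, and
was developed by Verbitsky [18]. What is added here is the finiteness result
of Section 5 and its pairing with a relation in Section 6. These bring
coherent sheaves into the problem for an arbitrary lattice, although no line
bundle of class $t\omega$ need exist, even on a finite cover of $X$.

Three questions are left open. For $N\ge4$, I have not been able to remove the
hypothesis on classes of type $(2,2)$. It is used only to prove (\ref{loc}),
and may be replaced by the assumption that every reflexive sheaf on $X$ is
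locally free. For $N\ge3$, the lattices whose tori contain subvarieties are
not classified. Finally, at $S=\pi^N$ we have shown that any $N$ states can be
removed, but for $N\ge2$ we have not found the exact excess, which for $N=1$
equals one [1].

\end{document}
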